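\documentclass[reqno]{amsart}

\usepackage{hyperref}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}

\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hint}{H_{\rm int}}
\newcommand{\bAb}{\beta_{\rm Ab}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The second critical field of Ginzburg-Landau theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We locate the field at which superconductivity disappears from the interior of a two-dimensional sample with large Ginzburg-Landau parameter $\kappa$. Up to exponentially small errors, the transition obeys a linear criterion: the bulk is superconducting when the lowest Landau level of the field inside the sample lies below $\kappa^2$, and normal otherwise. For the applied field this gives $H_{C_2}=\kappa+{\mathcal O}(\kappa^{-2})$. Above this value the order parameter decays on the scale $\kappa^{-1}$, uniformly up to the threshold. Below it, we prove Abrikosov's predictions for the density and for the number of vortices on the same scale.
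\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A Type II superconductor in an increasing magnetic field $H$ goes through three transitions. Vortices enter at $H_{C_1}$, the interior turns normal at $H_{C_2}$, and the remaining surface layer is lost at $H_{C_3}$. For large values of the material parameter $\kappa$, the first and the third of these fields are well understood \cite{SSbook,FHbook}. In particular, $H_{C_3}$ is given exactly by a linear eigenvalue problem, both for smooth samples \cite{FH1} and for samples with corners \cite{BF}. See \cite{KS,LS} for recent work on that eigenvalue problem.

No comparable statement has been available for $H_{C_2}$. Since Abrikosov \cite{Ab} one expects the transition at $H=\kappa$, where the lowest Landau level $\kappa H$ crosses $\kappa^2$. But the order parameter is non-trivial on both sides of this value, and it is pointed out in \cite[Section~4.1]{BF} that even the definition of $H_{C_2}$ is a difficulty.

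The transition has been approached from both directions. Above $\kappa$, concentration at the boundary was proved in \cite{Pan,Al1,BF}, and the surface layer is described in \cite{CR}. The localization length in these estimates is $[\kappa(H-\kappa)]^{-1/2}$, which reaches the size of the sample when $H-\kappa$ is of order $\kappa^{-1}$. Below $\kappa$, Sandier and Serfaty \cite{SS} computed the bulk energy for fixed $H/\kappa$ (see also \cite{HK}). Almog \cite{Al2} studied the loss of stability of the surface state, and the reduction to the lowest Landau level is due to Almog \cite{Al3} and to Aftalion and Serfaty \cite{AS}. Interior $L^\infty$-bounds were obtained in \cite{FH2} and, with a remainder which is a power of $\kappa$, in \cite{FK}. Fournais and Kachmar \cite{FK} also showed that the bulk energy overtakes the surface energy when $\kappa-H$ is of order $\kappa^{1/2}$. The asymptotics of the density in \cite{FK,Ka} accordingly concern the range $\kappa^{1/2}\ll\kappa-H\ll\kappa$. To our knowledge, no result tells the two phases apart when $|H-\kappa|$ is of order $\kappa^{-1}$ or smaller.

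In this paper we take the method used in \cite{BF} for $H_{C_3}$ and apply it to $H_{C_2}$. We obtain: 1) the value of $H_{C_2}$ up to ${\mathcal O}(\kappa^{-2})$, 2) a linear criterion for bulk superconductivity with exponentially small error, 3) the local density and vorticity of minimizers in the whole range $\kappa^{-2}\ll\kappa-H\ll\kappa$.

Throughout, $\Omega\subset\R^2$ is bounded and simply connected with Lipschitz boundary, so corners are allowed. We write $t(x)=\dist(x,\partial\Omega)$ and $p_{\bf A}=-i\nabla-{\bf A}$, and we consider
\begin{multline}\label{eq:GLF}
{\mathcal E}_{\kappa,H}[\psi,{\bf A}]=\int_\Omega\Big\{|p_{\kappa H{\bf A}}\psi|^2-\kappa^2|\psi|^2+\frac{\kappa^2}{2}|\psi|^4\Big\}\,dx\\
+\kappa^2H^2\int_{\R^2}|\curl{\bf A}-1|^2\,dx .
\end{multline}
Here $\psi\in W^{1,2}(\Omega;{\mathbb C})$, and ${\bf A}\in W^{1,2}_{\rm loc}(\R^2;\R^2)$ satisfies $\Div{\bf A}=0$ and $\curl{\bf A}-1\in L^2(\R^2)$. By a \emph{solution} we mean such a pair satisfying, in the weak sense,
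\begin{subequations}\label{eq:GL}
\begin{align}
p_{\kappa H{\bf A}}^2\psi&=\kappa^2(1-|\psi|^2)\psi&&\text{in }\Omega,\\
\kappa H\,(\partial_2,-\partial_1)\curl{\bf A}&=\Re(\overline\psi\,p_{\kappa H{\bf A}}\psi)\,1_\Omega&&\text{in }\R^2,\\
\nu\cdot p_{\kappa H{\bf A}}\psi&=0&&\text{on }\partial\Omega .
\end{align}
\end{subequations}
Minimizers exist and are solutions. Solutions are smooth in $\Omega$ and satisfy $|\psi|\le1$, see \cite{DGP,FHbook}.

The surface layer always has a tail in the interior, so a definition of $H_{C_2}$ needs a tolerance. Fix a non-empty open set ${\mathcal U}$ with $\overline{\mathcal U}\subset\Omega$ and a number $N>3$, as large as one likes. We call a minimizer \emph{normal in the bulk} if $\int_{\mathcal U}|\psi|^2\,dx\le\kappa^{-N}$. In analogy with the third critical field, let
\begin{align*}
\underline H_{C_2}(\kappa)&=\inf\{H>0:\text{ some minimizer of ${\mathcal E}_{\kappa,H}$ is normal in the bulk}\},\\
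\overline H_{C_2}(\kappa)&=\inf\{H>0:\text{ for all $H'>H$, all minimizers of ${\mathcal E}_{\kappa,H'}$}\\
&\hspace{6.2cm}\text{are normal in the bulk}\}.
\end{align*}
Our first result shows that the choice of ${\mathcal U}$ and $N$ hardly matters.

\begin{theorem}\label{thm:HC2}~\\
There are constants $C_0,C,c>0$, depending only on $\Omega$, such that for sufficiently large $\kappa$ every minimizer of ${\mathcal E}_{\kappa,H}$ has the following properties.
\begin{enumerate}
\item If $\kappa+C_0\kappa^{-2}\le H\le2\kappa$, then $|\psi(x)|\le Ce^{-c\kappa t(x)}$ for all $x\in\Omega$.
\item If $0<H\le\kappa-C_0\kappa^{-2}$, then $\int_{\mathcal U}|\psi|^2\,dx\ge c\,|{\mathcal U}|\,(1-H/\kappa)$.
\end{enumerate}
Moreover, for sufficiently large $\kappa$,
\begin{equation}\label{eq:HC2}
\kappa-C_0\kappa^{-2}\le\underline H_{C_2}(\kappa)\le\overline H_{C_2}(\kappa)\le\kappa+C_0\kappa^{-2}.
\end{equation}
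Only the lower bound on $\kappa$ depends on ${\mathcal U}$ and $N$.
\end{theorem}

The remainder in \eqref{eq:HC2} has a physical origin. The surface layer may carry a net current, which changes the field inside the sample. In terms of that field the transition is much sharper. Fix a point $x_0\in\Omega$ and define, for a given solution,
\begin{equation}\label{eq:mu}
\Hint:=H\curl{\bf A}(x_0),\qquad \mu:=1-\frac{\Hint}{\kappa}.
\end{equation}
Thus $\mu>0$ exactly when the Landau level $\kappa\Hint$ lies below $\kappa^2$. We write $\mu_+=\max(\mu,0)$.

\begin{theorem}\label{thm:Decay}~\\
There are $\kappa_0,C,c>0$ such that, for $\kappa\ge\kappa_0$ and $\kappa/2\le H\le2\kappa$, every solution of \eqref{eq:GL} satisfies
\begin{align}
|\psi(x)|^2&\le C\big(\mu_++e^{-c\kappa t(x)}\big)\qquad\text{for all }x\in\Omega,\label{eq:Decay}\\
|\Hint-H|&\le C\kappa^{-1}+C\kappa^{-1}(\kappa-H)_+ .\label{eq:HintSol}
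\end{align}
If the solution is a minimizer, then
\begin{equation}\label{eq:HintMin}
|\Hint-H|\le C\kappa^{-2}+C\kappa^{-1}(\kappa-H)_+ .
\end{equation}
\end{theorem}

\begin{remark}~\\
The decay rate in \eqref{eq:Decay} does not degenerate at $\mu=0$. This is a non-linear effect. The linearized equation at the Landau level has bounded solutions with no decay at all.
\end{remark}

Our last result is a converse to \eqref{eq:Decay}. It involves Abrikosov's constant $\bAb\in[1,\infty)$, which is the infimum of $\langle|V|^4\rangle/\langle|V|^2\rangle^2$ over periodic functions $V$ in the lowest Landau level (see \eqref{eq:beta}). All squares below have sides parallel to the axes.

\begin{theorem}\label{thm:Bulk}~\\
There is $M>0$ with the following property. For every $\eta>0$ there are $R,\mu_0,\kappa_1>0$ such that, if $\kappa\ge\kappa_1$, $\kappa/2\le H\le2\kappa$, and $(\psi,{\bf A})$ is a minimizer with $0<\mu\le\mu_0$, then the following holds in the set
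$$
\Omega_\mu:=\{x\in\Omega:\ \kappa\,t(x)\ge M\log(1/\mu)\}.
$$
\begin{enumerate}
\item For every square $Q\subset\Omega_\mu$ of side at least $R/\kappa$,
\begin{equation}\label{eq:Density}
\Big|\frac1{\mu|Q|}\int_Q|\psi|^2\,dx-\frac1{\bAb}\Big|\le\eta,\qquad
\Big|\frac1{\mu^2|Q|}\int_Q|\psi|^4\,dx-\frac1{\bAb}\Big|\le\eta .
\end{equation}
\item For every $x\in\Omega_\mu$ there is $r\in[R,R+1]$ such that $\psi$ has no zero on the circle with center $x$ and radius $r/\kappa$, and its degree on this circle differs from $r^2/2$ by at most $\eta r^2$.
\end{enumerate}
\end{theorem}

\begin{remark}~\\
A given compact subset of $\Omega$ lies in $\Omega_\mu$ as soon as $\mu\ge e^{-c\kappa}$, for a suitable $c>0$. Hence, outside an exponentially small interval, the sign of $\mu$ decides whether the bulk is superconducting. If $\kappa^{-2}\ll\kappa-H\ll\kappa$, then $\mu=(1-H/\kappa)(1+o(1))$ by \eqref{eq:HintMin}, and \eqref{eq:Density} becomes Abrikosov's formula for the density. Part (2) says that there is one vortex per flux quantum.

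We expect the order $\kappa^{-2}$ in \eqref{eq:HC2} to be optimal, because of flux quantization in the surface layer. We do not prove this, nor that the two fields in \eqref{eq:HC2} are equal. We make no claim about the value of $\bAb$ or the pattern formed by the vortices.
\end{remark}

The idea which we take from \cite{BF} (the proof of Theorem~4.1 there, which its authors developed with R.~Frank, and Section~5) is to test the equation against a localized copy of $\psi$ and let the quartic term absorb the induced field. Errors which are quartic in $\psi$ cannot move a linear threshold. What stops that argument at $\kappa(H-\kappa)\sim1$ is the localization error, which is quadratic in $\psi$.

We show that at the Landau level this error is quartic too. Let $D$ be the magnetic Cauchy-Riemann operator. The localization error involves only the product $|\psi|\,|D\psi|$, and at the threshold the equation forces $D\psi$ to be cubic in $\psi$. The resulting estimate, Proposition~\ref{prop:Local}, can also be seen as a local and quantitative form of the bound for entire solutions in \cite{FH2}, whose proof likewise rests on the lowest Landau level.

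\section{Analysis of the model problem}
\subsection{The lowest Landau level}~\\
Let ${\bf F}(y)=\frac12(-y_2,y_1)$, $z=y_1+iy_2$ and
$$
D_0=(p_{\bf F})_1+i(p_{\bf F})_2=-2i(\partial_{\bar z}+z/4).
$$
We denote by ${\mathcal L}$ the space of bounded solutions of $D_0U=0$ on $\R^2$. These are the bounded functions of the form $g(z)e^{-|z|^2/4}$ with $g$ entire. The following facts are standard, see for instance \cite{ABN}. The operator $\Pi$ with kernel
$$
\Pi(z,z')=\frac1{2\pi}\,e^{z\overline{z'}/2-|z|^2/4-|z'|^2/4},\qquad|\Pi(z,z')|=\frac1{2\pi}\,e^{-|z-z'|^2/4},
$$
maps $L^\infty(\R^2)$ into ${\mathcal L}$ and is the identity on ${\mathcal L}$. It commutes with the magnetic translations $T_\lambda U(y)=e^{i{\bf F}(\lambda)\cdot y}U(y-\lambda)$.

Consequently, if $g\in L^\infty$ agrees with some $V\in{\mathcal L}$ on a set $S$, then
\begin{equation}\label{eq:Paste}
|\Pi g(y)-V(y)|\le C\|g-V\|_\infty\,e^{-\dist(y,\R^2\setminus S)}.
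\end{equation}

If $P^2\in2\pi{\mathbb N}$, then $T_{(P,0)}$ and $T_{(0,P)}$ commute. We call a function \emph{periodic} if it is invariant under both of them for some such $P>0$. Its modulus is then periodic in the usual sense, and we write $\langle\cdot\rangle$ for the mean over a period. Theta functions give non-zero periodic elements of ${\mathcal L}$. We set
\begin{equation}\label{eq:beta}
\bAb:=\inf\Big\{\frac{\langle|V|^4\rangle}{\langle|V|^2\rangle^2}:\ V\in{\mathcal L}\setminus\{0\}\text{ periodic}\Big\}.
\end{equation}
Let $W(\zeta)=\frac12|\zeta|^4-|\zeta|^2$. Optimizing over multiples of $V$ gives
\begin{equation}\label{eq:eAb}
\inf\{\langle W(V)\rangle:\ V\in{\mathcal L}\text{ periodic}\}=-\frac1{2\bAb}.
\end{equation}
Up to normalization, this is the Abrikosov energy of \cite{AS,FK}.

\subsection{Ground states}

\begin{definition}~\\
A function $U\in{\mathcal L}$ is a ground state if
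\begin{equation}\label{eq:GS}
\int_{\R^2}\{W(U+\phi)-W(U)\}\,dy\ge0
\end{equation}
for all $\phi\in{\mathcal L}$ such that $e^{|y|^2/8}\phi$ is bounded.
\end{definition}

The next proof is a local comparison argument in the spirit of \cite{SS}, with $\Pi$ in place of cut-off functions.

\begin{proposition}\label{prop:Model}~\\
Given $C_*,\eta>0$, there is $R\ge1$ such that every ground state with $\|U\|_\infty\le C_*$ has the following properties.
\begin{enumerate}
\item For every square $Q$ of side at least $R$, the means of $|U|^2$ and $|U|^4$ over $Q$ differ from $1/\bAb$ by at most $\eta$.
\item For every disc of radius $r\ge R$, the number of zeros of $U$ in the disc, counted with multiplicity, differs from $r^2/2$ by at most $\eta r^2$.
\end{enumerate}
\end{proposition}

\begin{proof}~\\
Constants in this proof may depend on $C_*$. Let $Q$ have side $\ell\ge1$. We will use that $\int_{\R^2}e^{-\dist(y,\partial Q)}\,dy\le C\ell$.

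Let $V\in{\mathcal L}$ be periodic. The function $\phi=\Pi(1_Q(V-U))$ is admissible in \eqref{eq:GS}. By \eqref{eq:Paste}, $U+\phi$ differs from $V$ in $Q$, and from $U$ outside $Q$, by at most $C_Ve^{-\dist(y,\partial Q)}$. Hence
\begin{equation}\label{eq:ModelUp}
\int_QW(U)\,dy\le\int_QW(V)\,dy+C_V\ell\le\ell^2\langle W(V)\rangle+C_V'\ell .
\end{equation}

For the opposite bound, take a square $Q'\supset Q$ of side $P\in[\ell,\ell+3]$ with $P^2\in2\pi{\mathbb N}$. Let $g$ be the periodic extension of $U|_{Q'}$. Then $\Pi g$ is a periodic element of ${\mathcal L}$, so \eqref{eq:eAb} and \eqref{eq:Paste} give
\begin{equation}\label{eq:ModelLow}
-\frac{P^2}{2\bAb}\le\int_{Q'}W(\Pi g)\,dy\le\int_QW(U)\,dy+C\ell .
\end{equation}
We choose $V$ almost optimal in \eqref{eq:eAb}. It follows from \eqref{eq:ModelUp} and \eqref{eq:ModelLow} that the mean of $W(U)$ over $Q$ tends to $-1/(2\bAb)$ as $\ell\to\infty$, uniformly in $U$ and in the position of $Q$.

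Next insert $\phi=\tau\,\Pi(1_QU)$, $\tau\in\R$, in \eqref{eq:GS} and differentiate at $\tau=0$. This gives $\Re\int(|U|^2-1)\overline U\,\Pi(1_QU)\,dy=0$. By \eqref{eq:Paste},
$$
\Big|\int_Q\big(|U|^4-|U|^2\big)\,dy\Big|\le C\ell .
$$
Together with the limit of the mean of $W(U)$, this proves (1).

By (1), there is $R_1$ such that every $y_1\in\R^2$ is within distance $R_1$ of a point $y_2$ with $|U(y_2)|^2\ge1/(2\bAb)$. If $z_j$ are the zeros of $U$, then
\begin{equation}\label{eq:Zeros}
\Delta\log|U|=2\pi\sum_j\delta_{z_j}-1 .
\end{equation}
In particular $\log|U|+|y-y_2|^2/4$ is subharmonic, so the integral of $\log|U|$ over $B(y_2,R_1+1)$ is at least $-C$. Since $\log|U|\le\log C_*$, we get $\|\log|U|\|_{L^1(B(y_1,1))}\le C$ for all $y_1$. Now test \eqref{eq:Zeros} against smooth functions which bound the indicator function of the disc from above and from below, and differ from it only on an annulus of width one. The number of zeros in the disc is found to be $r^2/2+{\mathcal O}(r)$, which gives (2).
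\end{proof}

\section{Basic estimates}
From now on $C$ and $c$ denote positive constants depending only on $\Omega$ and $x_0$. They may change from line to line. We measure lengths in units of $\kappa^{-1}$ and put
$$
\omega=\kappa\Omega,\qquad y_0=\kappa x_0,\qquad d(y)=\dist(y,\R^2\setminus\omega),\qquad\sigma=H/\kappa,
$$
$$
u(y)=\psi(y/\kappa),\qquad a(y)=H{\bf A}(y/\kappa),\qquad h=\curl a .
$$
The functional becomes
$$
E[u,a]=\int_\omega\Big\{|p_au|^2-|u|^2+\frac12|u|^4\Big\}\,dy+\kappa^2\int_{\R^2}(h-\sigma)^2\,dy .
$$
With $j=\Re(\overline u\,p_au)1_\omega$, the equations read
\begin{equation}\label{eq:GLs}
p_a^2u=(1-|u|^2)u,\qquad\kappa^2(\partial_2h,-\partial_1h)=j .
\end{equation}
The exterior of $\omega$ is connected and $h-\sigma\in L^2$. Hence $h-\sigma$ belongs to $W^{1,2}(\R^2)$ and vanishes outside $\omega$.

For $d(y)\ge1$ we define the local norm
$$
n(y):=\|u\|_{L^2(B(y,1))}\le\sqrt\pi .
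$$

\begin{lemma}\label{lem:Basic}~\\
Let $\kappa\ge1$ and $0<\sigma\le2$. For every solution and every $y$ with $d(y)\ge1$,
\begin{align}
|u(y)|+|p_au(y)|&\le Cn(y),\label{eq:Elliptic}\\
|\nabla h(y)|&\le C\kappa^{-2}n(y)^2,\label{eq:Gradh}\\
|h(y)-\sigma|&\le C\kappa^{-2}d(y)\le C\kappa^{-1}.\label{eq:hRough}
\end{align}
\end{lemma}

\begin{proof}~\\
Test the first equation against $\chi^2u$, with $\chi$ real and Lipschitz. This gives
$$
\int_\omega|p_a(\chi u)|^2\,dy\le\int_\omega(\chi^2+|\nabla\chi|^2)|u|^2\,dy .
$$
As $|u|\le1$, the second equation yields $\|\nabla h\|_{L^2(B)}\le C\kappa^{-2}$ for every disc $B\subset\R^2$ of radius $2$. If $B$ is centered on $\partial\omega$, then $h=\sigma$ on a fixed proportion of $B$, because the boundary is Lipschitz. Poincar\'e's inequality then gives $\|h-\sigma\|_{L^2(B)}\le C\kappa^{-2}$. Also, the means of $h$ over two such discs, with centers at distance at most one, differ by at most $C\kappa^{-2}$. Moving along a segment from the boundary to $y$, we obtain
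\begin{equation}\label{eq:hSob}
\|h-\sigma\|_{W^{1,2}(B(y,2))}\le C\kappa^{-2}d(y)\le C .
\end{equation}

In particular $h$ is bounded in $L^4(B(y,1))$. On this disc we can therefore pass to a gauge with $\Div a=0$ and $|a|\le C$, namely the rotated gradient of the Newton potential of $h1_{B(y,1)}$. In this gauge
$$
\Delta u=2ia\cdot\nabla u+(|a|^2-1+|u|^2)u,
$$
which is a linear equation with bounded coefficients. Interior $W^{2,4}$-estimates give $|u|+|p_au|\le Cn(y)$ on $B(y,1/2)$. By \eqref{eq:GLs}, $|\nabla h|\le C\kappa^{-2}n(y)^2$ on the same disc. This proves \eqref{eq:Elliptic} and \eqref{eq:Gradh}, and with \eqref{eq:hSob} also \eqref{eq:hRough}.
\end{proof}

We now introduce
$$
D=(p_a)_1+i(p_a)_2,\qquad v=Du,\qquad\varepsilon=1-h .
$$
The function $\varepsilon$ measures the local distance to the threshold, and $\varepsilon(y_0)=\mu$. Since $[(p_a)_1,(p_a)_2]=ih$, we have
\begin{equation}\label{eq:Factor}
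D^*D=p_a^2-h,\qquad DD^*=p_a^2+h .
\end{equation}
The first equation in \eqref{eq:GLs} is therefore equivalent to
\begin{equation}\label{eq:Dv}
D^*v=(\varepsilon-|u|^2)u .
\end{equation}

\section{Agmon estimates at the Landau level}
In Sections 4--6 we assume that $1/2\le\sigma\le2$ and that $\kappa$ is large. By \eqref{eq:hRough} we then have $1/4\le h\le3$ on $\omega_1:=\{d>1\}$. In the present section $(u,a)$ is an arbitrary solution.

\subsection{A cubic bound for $Du$}~\\
Let $G>0$ be the fundamental solution of $-\Delta+\frac14$ on $\R^2$. It satisfies
\begin{equation}\label{eq:G}
\int_{\R^2}G(y)e^{|y|/4}\,dy<\infty .
\end{equation}

\begin{lemma}\label{lem:Cubic}~\\
Let $f=|\varepsilon|n+n^3$ on $\omega_1$ and $f=1$ on $\R^2\setminus\omega_1$. Then $|v|\le C\,G*f$ on $\omega_1$.
\end{lemma}

\begin{proof}~\\
We apply $D$ to \eqref{eq:Dv}. By \eqref{eq:Factor} and Lemma~\ref{lem:Basic},
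$$
|(p_a^2+h)v|\le(|\varepsilon|+|u|^2)|v|+\big(|\nabla h|+2|u||p_au|\big)|u|\le Cf\quad\text{on }\omega_1 .
$$
Kato's inequality and the bound $h\ge1/4$ give $(-\Delta+\frac14)|v|\le Cf$ on $\omega_1$, in the sense of distributions.

Let $y\in\partial\omega_1$. Then $|v(y)|\le C$. Moreover $f=1$ on the unit disc centered at a point of $\partial\omega$ nearest to $y$, so $G*f(y)\ge c$. The lemma now follows from the maximum principle.
\end{proof}

\subsection{The local estimate}

\begin{proposition}\label{prop:Local}~\\
For large $\kappa$ and all $y$ with $d(y)\ge1$,
\begin{equation}\label{eq:Local}
n(y)^2\le C\varepsilon(y)_++Ce^{-cd(y)} .
\end{equation}
\end{proposition}

\begin{proof}~\\
We move the given point to the origin and write $L=d(0)$. As $n$ is bounded, we may assume that $L\ge4$. Let $s\in(0,1/4]$, to be fixed below, and set
$$
w(y)=e^{-s|y|},\qquad B'=B(0,L-1),\qquad X_q=\int_{B(0,L)}w|u|^q\,dy .
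$$
In this proof $\|\cdot\|_q$ is the norm of $L^q(B',w\,dy)$. Constants written $C_s$ may depend on $s$, and the others do not. By the inequality of Cauchy-Schwarz and Fubini's theorem,
\begin{equation}\label{eq:nX}
\|n\|_2^2\le CX_2,\qquad\|n\|_4^4+\sup_{B(0,1)}n^4\le CX_4 .
\end{equation}
We split $\varepsilon=\varepsilon_0+\delta$, where $\varepsilon_0=\varepsilon(0)$.

\smallskip\noindent\emph{The induced field.}
For a unit vector $\theta$ we have $|\delta(r\theta)|\le\int_0^r|\nabla h(\tau\theta)|\,d\tau$. Let $k(r)=(1+r)^{1/2}e^{-sr/2}$. Then $k\in L^1(0,\infty)$, and $r^{1/2}e^{-sr/2}\le k(r-\tau)k(\tau)$ for $0\le\tau\le r$. Young's inequality in the radial variable gives
$$
\|\delta\|_2^2\le C_s\int_{{\mathbb S}^1}\int_0^{L-1}(1+\tau)e^{-s\tau}|\nabla h(\tau\theta)|^2\,d\tau\,d\theta .
$$
We use \eqref{eq:Gradh} and \eqref{eq:nX}, treating $\tau\le1$ and $\tau\ge1$ separately, and find
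\begin{equation}\label{eq:delta}
\|\delta\|_2\le C_s\kappa^{-2}X_4^{1/2}.
\end{equation}

\smallskip\noindent\emph{Localization.}
Let $\chi\in C_0^\infty(B')$ satisfy $0\le\chi\le1$, $|\nabla\chi|\le2$ and $\chi=1$ on $B(0,L-2)$. Testing \eqref{eq:Dv} against $\chi wu$ gives
$$
\int\chi w\big(|v|^2+|u|^4-\varepsilon|u|^2\big)\,dy\le\int|\nabla(\chi w)|\,|u|\,|v|\,dy .
$$
The functions $u$, $v$ and $\varepsilon$ are bounded on $B'$, and the integral of $w$ over $\{|y|\ge L-2\}$ is at most $C_se^{-sL/2}$. Since $|\nabla w|=sw$, we obtain
\begin{equation}\label{eq:IMS}
X_4\le\varepsilon_0X_2+\|\delta\|_2X_4^{1/2}+s\int_{B'}w|u||v|\,dy+C_se^{-sL/2}.
\end{equation}

\smallskip\noindent\emph{The localization error.}
The function $f$ of Lemma~\ref{lem:Cubic} satisfies
$$
f\le\big(|\varepsilon_0|n+|\delta|n+n^3\big)1_{B'}+C\,1_{\R^2\setminus B'} .
$$
By \eqref{eq:G}, convolution with $G$ is bounded on $L^q(\R^2,w\,dy)$ for $q=1,\frac43,2$, uniformly in $s\le1/4$. Lemma~\ref{lem:Cubic}, H\"older's inequality and \eqref{eq:nX} therefore give
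\begin{align}
\int_{B'}w|u||v|\,dy
&\le C|\varepsilon_0|\,\|n\|_2^2+C\|n\|_4\big(\|\delta n\|_{4/3}+\|n^3\|_{4/3}\big)+C_se^{-sL/2}\nonumber\\
&\le C_1\big(|\varepsilon_0|X_2+\|\delta\|_2X_4^{1/2}+X_4\big)+C_se^{-sL/2},\label{eq:Quartic}
\end{align}
where $C_1$ is independent of $s$.

\smallskip\noindent\emph{Conclusion.}
Fix $s$ such that $sC_1\le1/4$. We insert \eqref{eq:delta} and \eqref{eq:Quartic} in \eqref{eq:IMS} and get
$$
\Big(\frac34-C_s\kappa^{-2}\Big)X_4\le\Big(\varepsilon_0+\frac{|\varepsilon_0|}4\Big)X_2+C_se^{-sL/2}.
$$
For large $\kappa$ the left side is at least $X_4/2$. The coefficient of $X_2$ is at most $\frac54(\varepsilon_0)_+$, and $X_2\le C_sX_4^{1/2}$. As $s$ is now fixed, it follows that
$$
X_4\le C(\varepsilon_0)_+^2+Ce^{-sL/2}.
$$
By \eqref{eq:nX} this implies \eqref{eq:Local}.
\end{proof}

\subsection{Exponential localization}~\\
Where the order parameter is small, so is the current. This lets us replace the function $\varepsilon$ in \eqref{eq:Local} by the single number $\mu$.

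\begin{proposition}\label{prop:Global}~\\
There is $d_0\ge1$ such that, for large $\kappa$ and $d(y)\ge d_0$,
\begin{align}
|\varepsilon(y)-\mu|&\le C\kappa^{-1}\mu_++C\kappa^{-2}e^{-cd(y)},\label{eq:epsConst}\\
n(y)^2&\le C\mu_++Ce^{-cd(y)}.\label{eq:nGlobal}
\end{align}
\end{proposition}

\begin{proof}~\\
A bounded Lipschitz domain satisfies the John condition. Thus $y$ can be joined to $y_0$ by a curve $\gamma:[0,l]\to\omega$, parametrized by arc length, with $l\le C\kappa$ and $d(\gamma(\tau))\ge c\tau$. We also have $d(\gamma(\tau))\ge d(y)-\tau$. Hence, with a smaller $c$,
$$
d(\gamma(\tau))\ge c\,(d(y)+\tau).
$$
For $d_0$ large the curve stays in $\omega_1$. Let $m$ be the maximum of $|\varepsilon-\mu|$ on the curve. Integrating \eqref{eq:Gradh} from $y_0$ and using \eqref{eq:Local}, we find
$$
m\le C\kappa^{-2}\big\{l\,(\mu_++m)+e^{-cd(y)}\big\}.
$$
For large $\kappa$ this gives \eqref{eq:epsConst}. Inserting \eqref{eq:epsConst} in \eqref{eq:Local} gives \eqref{eq:nGlobal}.
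\end{proof}

\section{Proof of Theorem~\ref{thm:Decay}}
The bound \eqref{eq:Decay} follows from \eqref{eq:Elliptic} and \eqref{eq:nGlobal} where $d\ge d_0$, and from $|u|\le1$ elsewhere.

Let
$$
\Theta:=|\mu-(1-\sigma)|=\kappa^{-1}|\Hint-H| .
$$
Comparing \eqref{eq:hRough} and \eqref{eq:epsConst} at a point with $d(y)=d_0$, we get
\begin{equation}\label{eq:Theta1}
\Theta\le C\kappa^{-2}+C\kappa^{-1}\mu_+ .
\end{equation}
Since $\mu_+\le(1-\sigma)_++\Theta$, this proves \eqref{eq:HintSol} for large $\kappa$.

Suppose now that $(u,a)$ is a minimizer. We bound the net surface current by changing the winding number of $u$ by one, as in Bloch's theorem on ground state currents \cite{Bohm}. We use the factorization of Lassoued and Mironescu \cite{LM}. For a complex Lipschitz function $\phi$,
$$
|p_a(\phi u)|^2=|\phi|^2|p_au|^2+\tfrac12\nabla|\phi|^2\cdot\nabla|u|^2+|u|^2|\nabla\phi|^2+2j\cdot\Im(\overline\phi\nabla\phi).
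$$
We test the first equation in \eqref{eq:GLs} against $(|\phi|^2-1)u$ and obtain
\begin{multline}\label{eq:LM}
0\le E[\phi u,a]-E[u,a]\\
=\int_\omega\Big\{|u|^2|\nabla\phi|^2+2j\cdot\Im(\overline\phi\nabla\phi)+\frac12|u|^4(1-|\phi|^2)^2\Big\}\,dy .
\end{multline}
Let $z$ be the complex coordinate centered at $y_0$, let $r=d(y_0)/2$, and let $B=B(y_0,r)$. Note that $r$ is a fixed multiple of $\kappa$. We take for $\phi$ the function $z/\max(|z|,r)$ or its complex conjugate. Then
$$
|\nabla\phi|^2\le2r^{-2},\qquad|\phi|=1\ \text{ outside }B,\qquad\curl\Im(\overline\phi\nabla\phi)=\pm2r^{-2}1_B .
$$
By the second equation in \eqref{eq:GLs} and an integration by parts,
$$
\int_\omega j\cdot\Im(\overline\phi\nabla\phi)\,dy=\pm\frac{2\pi\kappa^2}{|B|}\int_B(h-\sigma)\,dy .
$$
We use \eqref{eq:LM} with both signs. Together with \eqref{eq:Decay} and the bound $\int_\omega e^{-cd}\,dy\le C\kappa$, this gives
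\begin{align*}
\frac{4\pi\kappa^2}{|B|}\Big|\int_B(h-\sigma)\,dy\Big|&\le\frac2{r^2}\int_\omega|u|^2\,dy+\frac12\int_B|u|^4\,dy\\
&\le C\big(\kappa^{-1}+\mu_++\kappa^2\mu_+^2\big).
\end{align*}
On $B$ we have $d\ge r$, so by \eqref{eq:epsConst}
$$
h-\sigma=1-\sigma-\mu+{\mathcal O}(\kappa^{-1}\mu_++e^{-c\kappa}).
$$
Therefore
\begin{equation}\label{eq:Theta2}
\Theta\le C\big(\kappa^{-3}+\kappa^{-1}\mu_++\mu_+^2\big).
\end{equation}
We apply \eqref{eq:Theta2} if $\mu\le\kappa^{-1}$, and \eqref{eq:Theta1} otherwise. In both cases
$$
\Theta\le C\kappa^{-3}+C\kappa^{-1}\mu_+ .
$$
Using $\mu_+\le(1-\sigma)_++\Theta$ once more, we arrive at \eqref{eq:HintMin}.\qed

\section{Minimizers in the bulk}
\subsection{Reduction to the model problem}~\\
Suppose that $0<\mu<1$. By Proposition~\ref{prop:Global}, the function $f$ of Lemma~\ref{lem:Cubic} satisfies $f\le C(\mu^{3/2}+e^{-cd})$ on $\R^2$. We may take $c\le1/4$. Since $|\nabla d|\le1$, Lemma~\ref{lem:Cubic} and \eqref{eq:G} then give
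$$
|v|\le C(\mu^{3/2}+e^{-cd})\quad\text{on }\omega_1 .
$$
We combine this with \eqref{eq:Elliptic} and Proposition~\ref{prop:Global}. We can thus fix constants $M>1$ and $C_*$ such that, for small $\mu$, on the set $\{d\ge(M-1)\log(1/\mu)\}$,
\begin{equation}\label{eq:BulkBounds}
|u|+|p_au|\le C_*\mu^{1/2},\qquad|v|\le C_*\mu^{3/2},\qquad|\varepsilon-\mu|\le C_*\kappa^{-1}\mu .
\end{equation}

On a disc in $\omega$, with the origin placed at its center, we will use the \emph{radial gauge}
$$
a(y)=2{\bf F}(y)\int_0^1\tau h(\tau y)\,d\tau .
$$
In this gauge, for every constant $b$,
\begin{equation}\label{eq:Gauge}
|a(y)-b{\bf F}(y)|\le|y|\sup|h-b|,
\end{equation}
where the supremum is taken over the disc.

\begin{proposition}\label{prop:Blowup}~\\
Consider a sequence of minimizers with $\kappa\to\infty$, $\mu>0$ and $\mu\to0$. For each of them, place the origin at a point where $d\ge M\log(1/\mu)$, and use the radial gauge on $B_\mu=B(0,\log(1/\mu))$. Then a subsequence of the functions $\tilde u=\mu^{-1/2}u$ converges locally uniformly to a ground state $U$ with $\|U\|_\infty\le C_*$.
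\end{proposition}

\begin{proof}~\\
The bounds \eqref{eq:BulkBounds} hold on $B_\mu$, and these discs exhaust the plane. By \eqref{eq:Gauge}, $|a-{\bf F}|\le C\mu|y|$ on $B_\mu$. Hence
$$
|\tilde u|\le C_*,\qquad|\nabla\tilde u|\le C(1+|y|),\qquad|D_0\tilde u|\le C\mu(1+|y|).
$$
So a subsequence converges locally uniformly to some $U\in{\mathcal L}$ with $\|U\|_\infty\le C_*$.

Let $\phi\in{\mathcal L}$ with $e^{|y|^2/8}\phi$ bounded. Put $\tilde\phi=\chi\phi$, where $\chi\in C_0^\infty(B_\mu)$, $0\le\chi\le1$, $|\nabla\chi|\le2$, and $\chi=1$ for $|y|\le\log(1/\mu)-1$. Since $D_0\phi=0$,
$$
|D\tilde\phi|\le\big(C\mu|y|+|\nabla\chi|\big)|\phi| .
$$
By the Gaussian decay of $\phi$, the function $D\tilde\phi$ is ${\mathcal O}(\mu)$ both in $L^1$ and in $L^2$.

We now compare $u$ with $u+\mu^{1/2}\tilde\phi$, keeping $a$ fixed. The perturbation has compact support in $\omega$, so \eqref{eq:Factor} applies without boundary terms. We get
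\begin{align*}
0&\le\mu^{-2}\big(E[u+\mu^{1/2}\tilde\phi,a]-E[u,a]\big)\\
&=\int\Big\{\mu^{-1}|D\tilde\phi|^2+2\mu^{-3/2}\Re(\overline v\,D\tilde\phi)\Big\}\,dy\\
&\quad+\int\Big\{\frac12\big(|\tilde u+\tilde\phi|^4-|\tilde u|^4\big)-\frac\varepsilon\mu\big(|\tilde u+\tilde\phi|^2-|\tilde u|^2\big)\Big\}\,dy .
\end{align*}
By \eqref{eq:BulkBounds}, the first integral is ${\mathcal O}(\mu)$, and $\varepsilon/\mu\to1$ uniformly on $B_\mu$. The integrand in the second integral is bounded by a constant times $|\phi|$. Dominated convergence gives \eqref{eq:GS}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Bulk}}~\\
Let $M$ and $C_*$ be as in \eqref{eq:BulkBounds}. Let $R$ be given by Proposition~\ref{prop:Model} for $C_*$ and $\eta/2$. A square of side at least $R$ can be divided into equal squares with side in $[R,2R]$. It is therefore enough to prove (1) for squares whose rescaled side lies in this interval.

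If no $\mu_0$ and $\kappa_1$ work for (1), there is a sequence of minimizers with $\kappa\to\infty$ and $\mu\to0$, and of such squares, violating \eqref{eq:Density}. We apply Proposition~\ref{prop:Blowup} at the centers of the squares, and pass to a further subsequence along which the sides converge. The limit $U$ is a ground state. The mean of $|U|^2$ or of $|U|^4$ over the limiting square differs from $1/\bAb$ by at least $\eta$. This contradicts Proposition~\ref{prop:Model}(1).

Similarly, suppose that (2) fails along a sequence of points, and apply Proposition~\ref{prop:Blowup} at these points. The limit $U$ is not identically zero, so we can choose $r\in[R,R+1]$ such that $U$ has no zero on $\{|y|=r\}$. By uniform convergence, $\tilde u$ eventually has no zero on this circle and has the same degree as $U$. That degree is the number of zeros of $U$ inside the circle. The change of gauge is defined on the whole disc, so it does not affect the degree. Proposition~\ref{prop:Model}(2) now gives a contradiction.\qed

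\section{Proof of Theorem~\ref{thm:HC2}}
Let $C_2$ be the constant in \eqref{eq:HintMin} and put $C_0=4C_2$. If $\kappa+C_0\kappa^{-2}\le H\le2\kappa$, then $\Hint\ge\kappa$. Thus $\mu\le0$, and (1) follows from \eqref{eq:Decay}.

We turn to (2). Let $R$ and $\mu_0\le1/2$ be given by Theorem~\ref{thm:Bulk} for $\eta=1/(2\bAb)$. We claim that there is a fixed $\ell>0$ such that, for large $\kappa$,
\begin{equation}\label{eq:LowerSquare}
\int_Q|\psi|^2\,dx\ge c\,(1-\sigma)|Q|\quad\text{for all squares $Q\subset{\mathcal U}$ of side $\ell/\kappa$.}
\end{equation}
For large $\kappa$, disjoint squares of this kind fill at least half of the area of ${\mathcal U}$. So \eqref{eq:LowerSquare} implies (2).

Suppose first that $C_0\kappa^{-3}\le1-\sigma\le\mu_0/2$. For $\kappa\ge4C_2$, \eqref{eq:HintMin} gives
$$
\tfrac12(1-\sigma)\le\mu\le\tfrac32(1-\sigma)\le\mu_0 .
$$
In particular $\log(1/\mu)={\mathcal O}(\log\kappa)$, so ${\mathcal U}\subset\Omega_\mu$ for large $\kappa$. Hence \eqref{eq:LowerSquare} follows from \eqref{eq:Density}, for any $\ell\ge R$.

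Suppose next that $0<\sigma\le1-\mu_0/2$. The second variation of $E$ in $u$ is non-negative, which gives
\begin{equation}\label{eq:Second}
\int\big(|\phi|^2-|p_a\phi|^2\big)\,dy\le3\int|u|^2|\phi|^2\,dy\quad\text{for all }\phi\in C_0^\infty(\omega).
\end{equation}
We use the radial gauge on the disc inscribed in $\kappa Q$, and take $\phi=\chi(y/\ell)e^{-\sigma|y|^2/4}$. Here $\chi\in C_0^\infty(B(0,1/2))$ is fixed, with $0\le\chi\le1$ and $\chi=1$ on $B(0,1/4)$. The Gaussian solves $p_{\sigma{\bf F}}^2g=\sigma g$ and is radially decreasing, so
$$
\int|p_{\sigma{\bf F}}\phi|^2\,dy\le(\sigma+C\ell^{-2})\int|\phi|^2\,dy .
$$
By \eqref{eq:hRough} and \eqref{eq:Gauge}, $|a-\sigma{\bf F}|\le C\ell/\kappa$ on the support of $\phi$. We fix $\ell\ge R$ large and then take $\kappa$ large. The left side of \eqref{eq:Second} is then at least $\frac{\mu_0}4\int|\phi|^2\,dy\ge c$. Since $|\phi|\le1$, we obtain \eqref{eq:LowerSquare} in this case as well.

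It remains to prove \eqref{eq:HC2}. As $N>3$, part (2) shows that for large $\kappa$ no minimizer with $H\le\kappa-C_0\kappa^{-2}$ is normal in the bulk. By (1), every minimizer with $\kappa+C_0\kappa^{-2}\le H\le2\kappa$ is normal in the bulk. For $H\ge2\kappa$ we use \cite[Theorem~4.4]{BF}. It gives, for a bounded Lipschitz domain, constants $C,c>0$ such that all minimizers with $H\ge2\kappa$ and $\kappa$ large satisfy
$$
\int_\Omega e^{c\sqrt{\kappa H}\,t(x)}|\psi|^2\,dx\le C\int_\Omega|\psi|^2\,dx\le C|\Omega| .
$$
These minimizers are therefore normal in the bulk too, and \eqref{eq:HC2} follows.\qed

\end{document}
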